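\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\operatorname{N}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\HH}{\mathbb{H}^2}

\begin{document}

\title[Goeritz groups of the trivial knot]{Infinite generation of the Goeritz groups of bridge decompositions of the trivial knot}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hirose, Iguchi, Kin and Koda asked whether the Goeritz group of the $n$-bridge decomposition of the trivial knot is finitely generated for every $n$. We show that it is finitely generated only when $n\le 3$. It follows that the hyperelliptic Goeritz group of the $3$-sphere is infinitely generated in every genus $g\ge 3$, although the full Goeritz group is finitely generated in genus $3$. The proof uses families of height functions to show that loops of weak reducing disks are null-homologous, and hyperbolic geometry to show that a finite generating set would produce a loop which is not.
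\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

An \textit{$n$-bridge decomposition} $(V,W;\Sigma)$ of a link $L$ in $S^3$ is a splitting of $S^3$ along a sphere $\Sigma$ into two balls $V$ and $W$, each of which meets $L$ in a trivial tangle of $n$ strands.
Its \textit{Goeritz group}, introduced by Hirose, Iguchi, Kin and Koda \cite{HIKK}, is the orientation-preserving mapping class group of the triple $(S^3,V,L)$.
It can be identified with the group of mapping classes of the $2n$-punctured sphere that extend over both tangles.

Otal \cite{Ota82} proved that the trivial knot $O$ has a unique $n$-bridge decomposition for each $n$, so we may write $\cG(O;n)$ for its Goeritz group.
The double cover branched along $O$ turns this decomposition into the Heegaard splitting of $S^3$ of genus $g=n-1$.
The Goeritz group $\cG_g$ of that splitting contains the covering involution $\iota$, whose centralizer is called the \textit{hyperelliptic Goeritz group}.
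For $g\ge 2$, the quotient of this centralizer by $\langle\iota\rangle$ is $\cG(O;g+1)$; see \cite{HIKK}.

The groups $\cG(O;1)$ and $\cG(O;2)$ are finite.
The group $\cG(O;3)=\cG_2/\langle\iota\rangle$ is finitely generated by a theorem of Goeritz \cite{Goe33}.
For other links, Iguchi and Koda \cite{IK21} showed that bridge decompositions of distance at least $6$ have finite Goeritz groups.
The following problem was left open in \cite[Question 2.10]{HIKK}: is the Goeritz group of a bridge decomposition always finitely generated, and in particular, is this so for $\cG(O;n)$ for every $n$?

This is the counterpart for knots of the Powell Conjecture, which proposes a finite generating set for $\cG_g$.
Freedman and Scharlemann \cite{FS18} proved that conjecture for $g=3$.
Cho, Koda and Lee \cite{CKL} gave a short second proof.
They used families of height functions, in the manner of Ivanov \cite{Iva02}, to show that the disk complex is simply connected.
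From this they deduced that any two weak reducing disks are joined by a weak reducing sequence, and then that the reducing sphere complex is connected, which suffices by work of Zupan \cite{Zup20}.
A proof in all genera has been announced by Iguchi \cite{Igu26}; we make no use of it.

\bigskip

In this paper we apply the method of \cite{CKL} one dimension higher.
Height functions show that weak reducing disks of the trivial knot are joined by paths, and also that every loop of such disks is null-homologous.
For bridge decompositions, the second fact turns out to be an obstruction to finite generation.
We construct $1$-cocycles supported on disks of arbitrarily high complexity, and show that a finite generating set would give a loop on which one of them does not vanish.

Several other known ideas enter the proof.
The argument with height functions is also close to Bachman's topological index theory \cite{Bac10}.
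We describe curves in a surface with a marked point by regions of the hyperbolic plane, following Kent, Leininger and Schleimer \cite{KLS09}.
We find complicated disks by the limiting argument of Kobayashi and Luo (see \cite{MM99,Hem01}).
The elements of the Goeritz group that our cocycles detect are analogues of the eyeglass twists of \cite{FS18}.

Our main result answers the question of \cite{HIKK} for every $n$.

\begin{theorem}\label{main_theorem}
The Goeritz group $\cG(O;n)$ of the $n$-bridge decomposition of the trivial knot is finitely generated if and only if $n\le 3$.
\end{theorem}

Passing to the double branched cover, we obtain the following.

\begin{corollary}\label{cor:hyperelliptic}
For $g\ge 3$, the hyperelliptic Goeritz group of the genus-$g$ Heegaard splitting of $S^3$ is not finitely generated.
\end{corollary}

Thus the finitely generated group $\cG_3$ contains an involution whose centralizer is not finitely generated.
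We also show that the main theorem of \cite{CKL}, the connectivity of the reducing sphere complex in genus $3$, fails for the $4$-bridge decomposition (Corollary \ref{cor:reducing}).

\section{Bridge disks and weak reducing disks}\label{sec:disks}

From now on, $(V,W;\Sigma)$ is the $n$-bridge decomposition of $O$ with $n\ge 4$, and $\cG=\cG(O;n)$.
The points of $P=\Sigma\cap O$ are called \textit{punctures}.
We write $\N(X)$ for a regular neighborhood of $X$ in $\Sigma$, and $i(\cdot,\cdot)$ for the geometric intersection number.
Standard facts on point pushing, laminations and pseudo-Anosov maps can be found in \cite{FM12,FLP}.

\vspace{1em}

A simple closed curve in a punctured sphere is \textit{essential} if it has at least two punctures on each side.
A \textit{$V$-meridian} is an essential curve in $\Sigma-P$ that bounds a disk in $V-O$.
Note that any curve bounding such a disk has an even number of punctures on each side.
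A \textit{$V$-shadow} is an arc in $\Sigma$ which, together with a strand of $V\cap O$, bounds a bridge disk in $V$.
We use the same terms for $W$ and for other trivial tangles.
For a shadow $v$, the curve $v^\circ=\partial\N(v)$ is a meridian.
For a meridian $v$ we put $v^\circ=v$.
Since $O$ is connected, no curve is a meridian of both $V$ and $W$, and no strand in $V$ has the same pair of endpoints as a strand in $W$.

Curves and arcs will be called \textit{disjoint} if they do not meet outside $P$; thus disjoint shadows may share endpoints.
Let $\cD$ be the simplicial complex whose vertices are the isotopy classes of meridians and shadows of $V$ and $W$, and whose simplices are the sets of vertices with pairwise disjoint representatives.
Let $\cD^\circ$ be the full subcomplex spanned by the meridians.
In Appendix \ref{sec:appendix} we prove that every finite subcomplex of $\cD^\circ$ is null-homotopic in $\cD$ (Theorem \ref{thm:null}).

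By Otal's theorem there is a circle in $\Sigma$ which the punctures divide into arcs
\[ a_1,\ b_1,\ a_2,\ b_2,\ \ldots,\ a_n,\ b_n \]
in this cyclic order, where the $a_j$ are $V$-shadows and the $b_j$ are $W$-shadows.
We call it a \textit{necklace}.

A $V$-shadow $v$ and a $W$-shadow $w$ form a \textit{cancelling pair} if they are disjoint and share an endpoint.
Pushing the strand over $v$ through $\Sigma$ along its bridge disk then gives the $(n-1)$-bridge decomposition of $O$.
The original decomposition is recovered by a perturbation in a small ball about a puncture, and this ball meets $\Sigma$ in $\N(v\cup w)$.
Hence every meridian of the smaller decomposition, once it is isotoped off $\N(v\cup w)$, is a meridian of the original one.

We begin with two elementary lemmas.

\begin{lemma}\label{lem:wave}
Let $e_1,\ldots,e_p$ be meridians of a trivial tangle that bound disjoint twice-punctured disks in the boundary sphere.
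Let $z$ be a meridian of the same tangle which meets $e_1\cup\cdots\cup e_p$ transversely, nontrivially and without bigons.
Then $z$ contains an arc $y$, with interior outside the twice-punctured disks and with both ends on one $e_j$, such that the union of $y$ and an arc of $e_j$ bounds a disk in the complement of the tangle.
\end{lemma}

\begin{proof}
Span the $e_j$ by disjoint disks, and span $z$ by a disk that meets them only in arcs.
An outermost subdisk of the latter meets $z$ in an arc $y$ with both ends on one $e_j$.
Adding a subdisk of the disk bounded by $e_j$, we see that $y$ closes up along $e_j$ to a curve bounding a disk in the complement of the tangle.
If $y$ lay in a twice-punctured disk, this curve would enclose exactly one puncture, which is impossible.
\end{proof}

\begin{lemma}\label{lem:two_shadows}
Let $v$ and $v'$ be disjoint non-isotopic shadows of the same strand in $W$.
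Then each component $r$ of $\partial\N(v\cup v')$ is a $W$-meridian.
\end{lemma}

\begin{proof}
Both $v$ and $v'$ are parallel to the strand, so $r$ is homotopic in $W-O$ to a power of a small loop around that strand.
The group $H_1(W-O)$ is freely generated by such loops, one for each strand.
The disk in $\Sigma$ bounded by $r$ and missing $v\cup v'$ contains neither endpoint of our strand, so the exponent is zero.
By Dehn's lemma, $r$ bounds a disk in $W-O$.
As $v$ and $v'$ are not isotopic, $r$ has punctures on both sides, and so it is essential.
\end{proof}

We will also use the contractibility of disk complexes \cite{McC91}, in the form given in \cite[Theorem 4.2]{Cho08}: a nonempty full subcomplex of the disk complex of a handlebody is contractible if it is closed under surgery along outermost subdisks.
Applied to the exteriors of the two tangles, this gives the following.

\begin{itemize}
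\item[$(*)$] The $V$-meridians disjoint from a given, possibly empty, multicurve span a subcomplex of $\cD^\circ$ that is empty or contractible. The same holds for $W$.
\end{itemize}

A \textit{partner} of a simplex of $W$-vertices of $\cD$ is a $V$-vertex disjoint from all of its vertices.
Let $\cW$ be the subcomplex of $\cD$ formed by the simplices of $W$-vertices that have a partner.
Let $\cW^\circ\subset\cW$ be formed by the simplices of $W$-meridians that have a $V$-meridian as a partner.
The vertices of $\cW^\circ$ are the boundaries of the \textit{weak reducing disks} in $W$.
The group $\cG$ acts on both complexes.

The first half of the next lemma corresponds to the key lemma of \cite{CKL}.

\begin{lemma}\label{key_lemma}
The complex $\cW^\circ$ is connected, and every loop in $\cW^\circ$ is null-homologous in $\cW$.
\end{lemma}

\begin{proof}
Consider the simplicial map $\cD\to[0,1]$ that sends the $V$-vertices to $0$ and the $W$-vertices to $1$.
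Let $X$ be the preimage of $1/2$, and let $X^\circ=X\cap\cD^\circ$.
The cells of $X$ are the products $\sigma\times\tau$ of a simplex $\sigma$ of $V$-vertices and a simplex $\tau$ of $W$-vertices disjoint from it.
Projection to the second factor maps $X$ to $\cW$ and $X^\circ$ to $\cW^\circ$.

By $(*)$, $X^\circ$ cuts $\cD^\circ$ into two contractible halves.
So the Mayer--Vietoris map $H_{j+1}(\cD^\circ)\to\widetilde H_j(X^\circ)$ is an isomorphism for $j\ge0$.
By Theorem \ref{thm:null}, the map $H_{j+1}(\cD^\circ)\to H_{j+1}(\cD)$ is zero.
By naturality,
\begin{equation}\label{eq:zero}
\widetilde H_j(X^\circ)\to\widetilde H_j(X)\quad\text{is zero for all } j\ge 0.
\end{equation}

Every edge of $\cW^\circ$ lifts to an edge of $X^\circ$, and the preimage in $X^\circ$ of a vertex of $\cW^\circ$ is connected by $(*)$.
Hence every edge loop in $\cW^\circ$ is the image of a loop in $X^\circ$.
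The second assertion now follows from \eqref{eq:zero} with $j=1$.

By \eqref{eq:zero} with $j=0$, any two vertices of $\cW^\circ$ are joined by a sequence of vertices of $\cD$ that belong alternately to $W$ and $V$, consecutive ones being disjoint.
Replace each term $v$ by $v^\circ$.
Consecutive terms remain disjoint unless they came from a cancelling pair $(v,w)$.
In that case, since $n-1\ge 3$, a necklace of the $(n-1)$-bridge decomposition provides a $V$-meridian $v'$ and a $W$-meridian $w'$ that are disjoint from each other and from $\N(v\cup w)$.
We insert them to get $v^\circ,w',v',w^\circ$.
In this way we obtain an alternating sequence of meridians in which consecutive terms are disjoint.
By $(*)$, two $W$-meridians disjoint from the same $V$-meridian are joined by a path in $\cW^\circ$.
This proves the first assertion.
\end{proof}

\section{Disks disjoint from a fixed bridge}\label{sec:bridge}

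Fix a necklace, and put
\[ a=a_n,\qquad b=b_n,\qquad \alpha=a^\circ,\qquad r_0=b_1^\circ,\qquad m=n-1\ge 3. \]
Let $\cL$ be the full subcomplex of $\cD$ spanned by the $W$-vertices disjoint from $a$.
It is contained in $\cW$ and contains $r_0$.
A shadow in $\cL$ that shares an endpoint with $a$ is called a \textit{dual shadow}; an example is $b$.
The aim of this section is to divide the vertices of $\cL$ into two classes so that every edge between the classes is very complicated (Lemma \ref{lem:sign}).

\vspace{1em}

Cancelling the pair $(a,b)$ gives an $m$-bridge decomposition with tangles $V'$ and $W'$.
The tangle $V'$ is obtained from $V\cap O$ by deleting the strand over $a$.
The tangle $W'$ is obtained from $W\cap O$ by merging two strands along an arc $a^+$ that runs parallel to $a$, just inside $W$.
Its necklace is $a_1,b_1',\ldots,a_m,b'_m$, where $b_j'=b_j$ for $j<m$ and $b'_m=b_m\cup a\cup b$.

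Let $\Sigma'$ be the sphere $\Sigma$ punctured only at the $2m$ points of $P-\partial a$.
We regard the arc $a$ as a marked point $\ast$ of $\Sigma'$, so that curves in $\Sigma-P$ disjoint from $a$ are the same as curves in $\Sigma'-\{\ast\}$.
For such a curve $r$, we write $\bar r$ for its isotopy class in $\Sigma'$.
If $r$ is a meridian in $\cL$, then $r\neq\alpha$, and so $\bar r$ is essential in $\Sigma'$.

Let $\cN_0$ be the closure of the set of $V'$-meridians in the space $\PML(\Sigma')$ of projective measured laminations, and define inductively
\[ \cN_{k+1}=\{\lambda\in\PML(\Sigma') \mid i(\lambda,\lambda')=0 \text{ for some }\lambda'\in\cN_k\}. \]
These sets are compact and increase with $k$.
A curve within distance $k$ of a $V'$-meridian in the curve graph of $\Sigma'$ belongs to $\cN_k$.

\begin{lemma}\label{lem:deep}
For each $k$ there is a $W$-meridian $e$, disjoint from $a\cup b$ and enclosing exactly the two endpoints of $b_1$, such that $\bar e\notin\cN_k$.
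\end{lemma}

\begin{proof}
Let $\beta_j=\partial\N(b'_j)$ for $1\le j\le m$.
We first show that a lamination $\sum_j t_j\beta_j$ with all $t_j>0$ does not belong to $\cN_0$.
Let $\Pi$ be the $m$-holed sphere bounded by $a_1^\circ,\ldots,a_m^\circ$.
A simple closed geodesic $z$ sufficiently close to this lamination in $\PML(\Sigma')$ has long segments close to each $\beta_j$.
So $z\cap\Pi$ contains an arc parallel to each $b'_j$.
These $m$ arcs cut $\Pi$ into two disks, each of which meets each component of $\partial\Pi$ in a single arc.
Thus no essential arc of $z\cap\Pi$ has both ends on the same component of $\partial\Pi$.
By Lemma \ref{lem:wave}, $z$ is not a $V'$-meridian.

Let $\mathcal T$ be the group generated by the Dehn twists along $W'$-meridians.
It preserves the set of $W'$-meridians and fixes every puncture.
Write the tangle $W'$ as the product of an $m$-punctured disk with an interval $I$.
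Since $m\ge3$, there are essential arcs $x$ and $x'$ in the punctured disk, with ends on its boundary, such that no essential arc or curve misses both.
The meridians $\partial(x\times I)$ and $\partial(x'\times I)$ then fill $\Sigma'$.
By Thurston's construction, $\mathcal T$ contains a pseudo-Anosov element $\theta$.
Let $\nu$ be its attracting lamination.

Let $T\in\mathcal T$ be the product of the twists along the $\beta_j$.
Then $T^p(\nu)$ converges projectively to $\sum_j i(\nu,\beta_j)\beta_j$ as $p\to\infty$.
After conjugating $\theta$ by a power of $T$, we may therefore assume that $\nu\notin\cN_0$.
As $\nu$ is filling and uniquely ergodic, the only projective lamination having zero intersection with $\nu$ is $\nu$ itself.
Hence $\nu\notin\cN_k$.
The $W'$-meridians $\theta^p(\beta_1)$ converge to $\nu$, so one of them lies outside $\cN_k$.
Isotoping it off $\N(a\cup b)$ gives $e$.
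\end{proof}

Suppose that $\Sigma'$ is given a complete hyperbolic metric of finite area, and identify each class $\bar r$ with its geodesic.
Let $\pi:\HH\to\Sigma'$ be the universal covering, and fix a point $x_0$ over $\ast$.

Let $r$ be a meridian in $\cL$.
Each lift of $r$ has the same ends as a lift of $\bar r$, and $x_0$ selects one of its sides.
Let $R(r)$ be the intersection of the corresponding open half-planes.
Equivalently, $R(r)$ is the component of $\HH-\pi^{-1}(\bar r)$ into which $x_0$ is carried by the lift of an isotopy that straightens $r$.
A dual shadow $v$ is an arc from $\ast$ to a puncture of $\Sigma'$, and its lift starting at $x_0$ ends at a parabolic point $\xi(v)$.
These objects have the following properties.

\begin{itemize}
\item[(R1)] If $r$ and $r'$ are disjoint meridians in $\cL$, then $R(r)\cap R(r')\neq\emptyset$.
\item[(R2)] If a dual shadow $v$ is disjoint from a meridian $r$ in $\cL$, then $R(r)$ contains all sufficiently small horoballs centered at $\xi(v)$.
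\item[(R3)] Pushing $\ast$ along $\ell\in\pi_1(\Sigma',\ast)$ moves all the $R(r)$ and $\xi(v)$ by the deck transformation $\ell^{\pm1}$, where the sign depends only on conventions.
\end{itemize}

The last two are immediate from the definitions.
For (R1), if $\bar r\neq\bar r'$, we straighten both curves by a single isotopy.
If $\bar r=\bar r'$, then $r$ and $r'$ cobound an annulus in $\Sigma'$.
This annulus does not contain $\ast$, since otherwise a strand in $W$ would join the two endpoints of $a$.
So $r$ and $r'$ are the same vertex of $\cL$.

\begin{lemma}\label{lem:line}
For each $k\ge1$ there are a hyperbolic metric on $\Sigma'$ and a properly embedded line $\zeta\subset\HH$, with $\pi(\zeta)$ compact, which satisfy the following.
\begin{enumerate}
\item If $r$ is a meridian in $\cL$ with $\bar r\in\cN_k$, then $R(r)\cap\zeta=\emptyset$.
\item There are meridians $r_+$ and $r_-$ in $\cL$, both in the $\cG$-orbit of $r_0$, such that $R(r_+)$ and $R(r_-)$ lie in different components of $\HH-\zeta$.
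\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:deep}, choose $e$ with $\bar e\notin\cN_{k+2}$, and choose a metric in which the curve $e$ is a geodesic.
Let $Y$ be the closure of the component of $\Sigma'-e$ containing $\ast$; it has $2m-2$ punctures.
The closure $\widetilde Y$ of $R(e)$ is the universal cover of $Y$, with deck group $\Gamma=\pi_1(Y,\ast)$.
Let $\mathcal Y$ be the set of all components of $\gamma\cap Y$, where $\gamma$ runs over the simple closed geodesics in $\cN_k$.
Every such $\gamma$ crosses $e$, so the members of $\mathcal Y$ are essential arcs in $Y$.

\vspace{0.5em}

\noindent Step $1$. \textit{The arcs in $\mathcal Y$ have uniformly bounded length.}

Otherwise there are geodesics $\gamma_j\in\cN_k$ containing arcs in $Y$ whose lengths tend to infinity.
Passing to a subsequence, the $\gamma_j$ converge to some $\lambda'\in\cN_k$ in $\PML(\Sigma')$, and to a compact geodesic lamination $\Lambda$ in the Hausdorff topology.
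The lamination $\Lambda$ contains the support of $\lambda'$, and it has a complete leaf lying in $Y$.
The closure of this leaf contains the support of a measured lamination $\lambda$.
Then $i(\lambda',\lambda)=0=i(\lambda,\bar e)$, so $\bar e\in\cN_{k+2}$, a contradiction.

\vspace{0.5em}

Delete from $W'$ the strand whose endpoints are enclosed by $e$, and let $F$ be the fundamental group, based at $\ast$, of the complement of the remaining strands.
It is a free group of rank $m-1\ge2$.
The inclusion induces a surjection $\rho:\Gamma\to F$, which kills the stabilizer of every boundary line of $\widetilde Y$.
Let $\mu\in F$ be the class of a small loop based at $\ast$ that encircles $a^+$.
It is nontrivial, since it is nontrivial in homology.

\vspace{0.5em}

\noindent Step $2$. \textit{Let $r$ be a meridian in $\cL$ with $\bar r\in\cN_k$, and let $x\in R(r)\cap R(e)$. Then there is $y\in\mathcal Y$ such that $x$ lies in a component $Z$ of $\widetilde Y-\pi^{-1}(y)$ for which $\rho(\Stab_\Gamma Z)$ is a proper free factor of $F$ containing $\mu$.}

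Since $x\in R(r)$, there is an isotopy of $\Sigma'$ that straightens $r$ and whose lift carries $x_0$ to $x$.
Since $x\in R(e)$, there is also an isotopy supported in the interior of $Y$ whose lift carries $x_0$ to $x$; let $\chi$ be its final map.
The two tracks of $\ast$ are homotopic, so by the Birman exact sequence the two final maps are isotopic relative to $\ast$.
Thus $r$ is represented by the curve $\chi^{-1}(\bar r)$, which crosses $e$ and forms no bigon with it in $\Sigma'$.

By Lemma \ref{lem:wave}, this curve contains an arc $y_0=\chi^{-1}(y)$, with $y\in\mathcal Y$, that closes up along $e$ to the boundary of a disk $D$ in $W-O$.
As $\partial D$ misses $a$, we may take $a^+$ and the loop $\mu$ so close to $a$ that they miss $D$.
The disk $D$ then splits $F$ as $F_1*F_2$, where $F_1$ comes from the side containing $\ast$, and $\mu\in F_1$.
The factor $F_2$ is nontrivial, because $y_0$ has punctures of $Y$ on both sides.

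The fundamental groups of the two components of $Y-y_0$ map into $F_1$ and $F_2$, respectively.
They map onto them, since $\rho$ is surjective.
The fundamental group of the component containing $\ast$ is the stabilizer of its lift containing $x_0$.
The lift of $\chi$ commutes with $\Gamma$ and carries this lift to $Z$.
Hence $\rho(\Stab_\Gamma Z)=F_1$.

\vspace{0.5em}

\noindent Step $3$. \textit{Construction of $\zeta$ and proof of} (1).

Join two distinct boundary lines $A_1$ and $A_2$ of $\widetilde Y$ by a geodesic segment $s$.
Choose a compact connected set $K\subset\widetilde Y$ which is a neighborhood in $\widetilde Y$ of $s$ and of a fundamental segment of each $A_j$.

Consider all $y\in\mathcal Y$ and all components $Z$ of $\widetilde Y-\pi^{-1}(y)$ that meet $K$.
We claim that only finitely many subgroups $\Stab_\Gamma Z$ occur.
Since $y$ ends on $e$, the set $K$ meets $\pi^{-1}(y)$.
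Being connected, it meets a lift $\widetilde y$ in the frontier of $Z$.
By Step 1, there are only finitely many possibilities for the pair of boundary lines of $\widetilde Y$ joined by $\widetilde y$.
This pair determines the isotopy class of $y$ and the stabilizers of the two components adjacent to $\widetilde y$.
This proves the claim.

Let $E_1,\ldots,E_p$ be the proper free factors of $F$ that occur among the images of these subgroups under $\rho$.
Free factors are malnormal, so each set $\{u\in F\mid u^{-1}\mu u\in E_j\}$ is empty or a single coset of $E_j$.
By Neumann's lemma \cite{Neu54}, a group is never a finite union of cosets of subgroups of infinite index.
We can therefore choose $g\in\Gamma$ with
\begin{equation}\label{eq:g}
\rho(g)^{-1}\mu\,\rho(g)\notin E_1\cup\cdots\cup E_p.
\end{equation}
Let $\zeta$ be the line formed by the segment $gs$ and two rays issuing from its endpoints, one in $gA_1$ and one in $gA_2$.
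Its projection $e\cup\pi(s)$ is compact.

Suppose that $r$ is as in (1) and that $R(r)$ meets $\zeta$.
As $R(r)$ is open, it contains a point $x\in R(e)\cap guK$, where $u\in\Gamma$ stabilizes $A_1$ or $A_2$.
In particular $\rho(u)=1$.
Let $Z$ be given by Step 2.
Then $(gu)^{-1}Z$ meets $K$, and the image of its stabilizer is a proper free factor containing $\rho(g)^{-1}\mu\,\rho(g)$.
This contradicts \eqref{eq:g}.

\vspace{0.5em}

\noindent Step $4$. \textit{Proof of} (2).

Let $\ell\in\Gamma$ generate the stabilizer of $gA_1$.
It is conjugate in $\Gamma$ to a simple loop parallel to $e$.
So the push of $\ast$ along $\ell$ equals $(T_eT_c^{-1})^{\pm1}$, where $T$ denotes a Dehn twist and $c$ is a curve that cobounds with $e$ an annulus in $\Sigma'$ containing $\ast$.
In $\Sigma-P$, the curves $c$, $e$ and $\alpha$ bound a pair of pants.
Put
\[ \varphi=T_\alpha T_eT_c^{-1}. \]
Cut $V$ along a disk bounded by $\alpha$.
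Up to twists along $\alpha$, the map $\varphi$ slides the scar of this disk around a loop parallel to $e$, so it extends over $(V,V\cap O)$.
Exchanging the roles of $\alpha$ and $e$, it also extends over $(W,W\cap O)$.
Thus $\varphi\in\cG$.
It fixes $a$, and it acts on $\cL$ as the push along $\ell^{\pm1}$.

The dual shadow $b$ is disjoint from $e$ and from $r_0$.
By (R2), small horoballs centered at $\xi=\xi(b)$ lie in both $R(e)$ and $R(r_0)$.
As $j\to\infty$, the points $\ell^j\xi$ and $\ell^{-j}\xi$ converge to the two ends of $gA_1$.
So for large $j$, small horoballs centered at these two points lie in different components of $R(e)-gs$, and hence in different components of $\HH-\zeta$.

Put $r_\pm=\varphi^{\pm j}(r_0)$.
By (R3), $R(r_+)$ contains one of these two horoballs and $R(r_-)$ contains the other.
Moreover $\bar r_\pm=\bar r_0$ is disjoint from the $V'$-meridian $a_3^\circ$, so it lies in $\cN_1\subset\cN_k$.
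By (1), neither region meets $\zeta$, and (2) follows.
\end{proof}

\begin{lemma}\label{lem:sign}
For each positive integer $C$ there is a function $\varepsilon$ from the vertex set of $\cL$ to $\{0,1\}$ with the following properties.
\begin{enumerate}
\item There are meridians $r_+$ and $r_-$ in $\cL$, both in the $\cG$-orbit of $r_0$, with $\varepsilon(r_+)\neq\varepsilon(r_-)$.
\item If $\{v,v'\}$ is an edge of $\cL$ with $\varepsilon(v)\ne\varepsilon(v')$, then no $V$-meridian $z$ other than $\alpha$ satisfies both $i(z,v)\le C$ and $i(z,v')\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:line} with $k=8C+5$, and label the components of $\HH-\zeta$ by $0$ and $1$.
For each meridian $r$ in $\cL$, choose a point of $R(r)-\zeta$ and let $\varepsilon(r)$ be its label.
For a dual shadow $v$, small horoballs centered at $\xi(v)$ miss $\zeta$, and we let $\varepsilon(v)$ be their label.
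For any other shadow $v$ in $\cL$, the meridian $v^\circ$ lies in $\cL$, and we put $\varepsilon(v)=\varepsilon(v^\circ)$.
Then (1) follows from Lemma \ref{lem:line}(2).

Let $\{v,v'\}$ be an edge as in (2).
Put $u=v$ if $v$ is a dual shadow, and $u=v^\circ$ otherwise.
Define $u'$ from $v'$ in the same way.
We join $u$ to $u'$ by a path in $\cL$ in which each edge has a meridian as an endpoint.

\vspace{0.5em}

\noindent Case $1$. The vertices $v$ and $v'$ are shadows of the same strand.

We take the path $u,w,u'$, where $w$ is the component of $\partial\N(v\cup v')$ on the side of the circle $v\cup v'$ that does not contain the interior of $a$.
This is a meridian by Lemma \ref{lem:two_shadows}.

\vspace{0.5em}

\noindent Case $2$. The vertices $v$ and $v'$ are dual shadows of different strands.

We take the path $u,w,u'$, where $w=\partial\N(v\cup a\cup v')$.
This is a meridian, being the band sum of $v^\circ$ and $(v')^\circ$ along $a$.

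\vspace{0.5em}

\noindent Case $3$. Neither of the above holds.

Then $u$ and $u'$ are disjoint and at least one of them is a meridian.
We take the path $u,u'$.

\vspace{0.5em}

If the regions of all meridians on the path missed $\zeta$, then $\varepsilon$ would be constant along it, by (R1) and (R2).
So the path contains a meridian $r$ with $R(r)\cap\zeta\neq\emptyset$.
By Lemma \ref{lem:line}(1), $\bar r\notin\cN_k$.
Note that, in $\Sigma'$, the curve $r$ is isotopic to a boundary component of a regular neighborhood of $v$, $v'$ or $v\cup v'$.

Suppose that $z\ne\alpha$ is a $V$-meridian with $i(z,v)\le C$ and $i(z,v')\le C$.
Put $z$, $\alpha$, $v$ and $v'$ in pairwise minimal position, and collapse the twice-punctured disk bounded by $\alpha$ to $\ast$.
If $z$ misses $\alpha$, let $\kappa=z$.
Otherwise, let $\kappa$ be the loop through $\ast$ formed by the arc of $z$ that Lemma \ref{lem:wave} provides for $e_1=\alpha$.
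In both cases $\kappa$ bounds a disk in the complement of $V'$ and has punctures of $\Sigma'$ on both sides.
So it is a $V'$-meridian.

Apart from $\ast$, the curve $\kappa$ meets $v\cup v'$ in at most $2C$ points.
Hence $i(\kappa,\bar r)\le 4C+2$.
Two curves with intersection number $q$ are at distance at most $2q+1$ in the curve graph \cite[Lemma 2.1]{MM99}.
Therefore $\bar r\in\cN_{8C+5}=\cN_k$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
The case $n\le3$ was recalled in the introduction.
Let $n\ge4$, and suppose that $\cG$ is generated by finitely many elements $g_1,\ldots,g_p$.

By Lemma \ref{key_lemma}, for each $j$ there is an edge path in $\cW^\circ$ from $r_0$ to $g_j(r_0)$.
The union $\Omega$ of all $\cG$-translates of these paths is a connected graph containing the orbit of $r_0$.
As $\Omega$ has finitely many orbits of edges, there is an integer $C\ge2$ with the following property: for each edge $\{v,v'\}$ of $\Omega$, at least two distinct $V$-meridians $z$ satisfy $i(z,v)\le C$ and $i(z,v')\le C$.

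Let $\varepsilon$ and $r_\pm$ be given by Lemma \ref{lem:sign} for this $C$.
Call an edge of $\cW$ a \textit{crossing edge} if it lies in $\cL$ and $\varepsilon$ takes different values at its ends.
By Lemma \ref{lem:sign}(2), $\Omega$ contains no crossing edge.
Define an integral $1$-cochain $\omega$ on $\cW$ by
\[
\omega(v,v')=\begin{cases}
\varepsilon(v')-\varepsilon(v) & \text{if the edge } \{v,v'\} \text{ lies in }\cL,\\
0 & \text{otherwise.}
\end{cases}
\]

We claim that $\omega$ is a cocycle.
It is enough to consider a $2$-simplex $\tau$ of $\cW$ that contains a crossing edge $\{v,v'\}$.
Let $z$ be a partner of $\tau$.
The meridian $z^\circ$ meets each of $v$ and $v'$ at most twice, so $z^\circ=\alpha$ by Lemma \ref{lem:sign}(2).
Thus $z$ is $a$ or $\alpha$.
In either case all vertices of $\tau$ are disjoint from $a$, and $\tau$ lies in $\cL$.
Since $\omega$ is a coboundary on $\cL$, it vanishes on $\partial\tau$.
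This proves the claim.

By $(*)$, there is a path from $r_-$ to $r_+$ through $W$-meridians disjoint from $\alpha$.
It lies in both $\cL$ and $\cW^\circ$.
Close it up by a path from $r_+$ to $r_-$ in $\Omega$.
We obtain a loop in $\cW^\circ$ on which $\omega$ takes the value $\varepsilon(r_+)-\varepsilon(r_-)\neq0$.
This loop is not null-homologous in $\cW$, contrary to Lemma \ref{key_lemma}.
\end{proof}

The \textit{reducing sphere complex} of a bridge decomposition of $O$ has as its vertices the isotopy classes of essential curves in $\Sigma-P$ that bound, in each of $V$ and $W$, a disk meeting $O$ transversely once.
Its simplices are given by disjointness.

\begin{corollary}\label{cor:reducing}
The reducing sphere complex of the $4$-bridge decomposition of the trivial knot is disconnected.
\end{corollary}

\begin{proof}
A vertex expresses the decomposition as a connected sum of the $2$-bridge and $3$-bridge decompositions of $O$.
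An edge expresses it as a sum of three $2$-bridge decompositions.
By Otal's theorem, there are finitely many $\cG(O;4)$-orbits of vertices and edges.
The stabilizer of a vertex maps with cyclic kernel onto a subgroup of finite index in $\cG(O;2)\times\cG(O;3)$, so it is finitely generated.
If the complex were connected, $\cG(O;4)$ would be finitely generated.
\end{proof}

The contrast with the genus-$3$ Heegaard splitting comes from the element $\mu$ in the proof of Lemma \ref{lem:line}.
A stabilizing handle can be dragged along any loop in a Heegaard surface.
A cancelling pair of bridges is attached to the knot, and $\mu$ records this attachment.

Lemma \ref{key_lemma} depends on the spanning disks of the trivial knot, whereas most of Section \ref{sec:bridge} uses only the presence of a cancelling pair.
This suggests the following question.

\begin{question}
Let $n\ge4$. If an $n$-bridge decomposition of an arbitrary knot admits a cancelling pair, must its Goeritz group be infinitely generated?
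\end{question}

\appendix
\section{Null-homotopies in the disk complexes of bridge spheres of the trivial knot}\label{sec:appendix}

This appendix adapts the argument in the appendix of \cite{CKL}, with the level spheres of $S^3$ replaced by the spanning disks of $O$.
Every regular level will contain a vertex of $\cD$.
For this reason Sard's theorem can take the place of singularity theory, and any number of parameters is allowed.

Let $M$ be the exterior of $O$, and put $S=\Sigma\cap M$.
Fix a fibration $h:M\to S^1$ whose fibers are disks, each of which meets each component of $\partial S$ transversely in one point.
A \textit{height function} is a map of the form $h\circ\eta|_S:S\to S^1$, where $\eta$ is a diffeomorphism of $M$ that is the identity near $\partial M$.
We regard properly embedded arcs in $S$ as arcs in $\Sigma$ joining punctures.

\begin{lemma}\label{lem:level}
Every regular level set of a height function has a component that represents a vertex of $\cD$.
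\end{lemma}

\begin{proof}
The level set is the transverse intersection of $S$ with a disk $\Delta=(h\circ\eta)^{-1}(\vartheta)$.
It consists of $n$ arcs and some circles.
Circles that bound disks in $S$ can be removed by cutting and pasting $\Delta$, starting from an innermost one in $S$.
This does not change the other components that remain, and all the arcs remain.

If a circle is left, take one that is innermost in $\Delta$.
It bounds a disk in $V-O$ or $W-O$ and has punctures on both sides, so it is a meridian.
If no circle is left, an outermost arc in $\Delta$ cuts off a subdisk that lies on one side of $\Sigma$ and runs once along a strand.
That arc is a shadow.
\end{proof}

\begin{theorem}\label{thm:null}
For every finite subcomplex $Q$ of $\cD^\circ$, the inclusion $Q\to\cD$ is null-homotopic.
\end{theorem}

\begin{proof}
Represent the vertices of $Q$ by geodesics $r_1,\ldots,r_p$ in $S$.
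Span each $r_j$ by a disk $D_j$ in $V\cap M$ or $W\cap M$, in such a way that disks with disjoint boundaries are disjoint.
This is possible by the theorem of Meeks and Yau \cite{MY82}: in a compact $3$-manifold with convex boundary, least area disks spanning null-homotopic simple closed curves in the boundary exist, are embedded, and are disjoint when their boundaries are disjoint.
Choose ball neighborhoods $B_j$ of the $D_j$ in the interior of $M$ that are disjoint whenever the disks are.

Choose a closed interval $J\subset S^1$ so short that no $B_j$ is contained in $h^{-1}(J)$.
For each $j$, shrinking $D_j$ within $B_j$ gives an isotopy $\{\eta^j_t\}_{t\in[0,1]}$ of $M$, supported in $B_j$, with $\eta^j_0=\mathrm{id}$ and $\eta^j_1(D_j)\cap h^{-1}(J)=\emptyset$.
For $t=(t_1,\ldots,t_p)\in[0,1]^p$, put
\[ \eta_t=\eta^1_{t_1}\circ\cdots\circ\eta^p_{t_p},\qquad f_t=h\circ\eta_t|_S. \]

Let $\sigma(t)$ be the set of vertices of $\cD$ represented by a component of $f_t^{-1}(\vartheta)$ for some regular value $\vartheta$ of $f_t$ in $J$.
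It is nonempty by Sard's theorem and Lemma \ref{lem:level}.
It spans a simplex, because distinct level components of one function are disjoint.
A regular level set changes only by an isotopy under a small change of $t$, so the sets
\[ U_v=\{t\in[0,1]^p\mid v\in\sigma(t)\} \]
form an open cover of the cube.
A partition of unity subordinate to a finite subcover defines a continuous map $\Phi:[0,1]^p\to\cD$ such that $\Phi(t)$ lies in the simplex spanned by $\sigma(t)$.

Write a point of $Q$ in barycentric coordinates as $x=\sum_jx_jr_j$, and put $\delta=1/(p+1)$.
Define continuous maps $t:Q\to[0,1]^p$ and $q:Q\to Q$ by
\[ t(x)_j=\min\{1,x_j/\delta\},\qquad
q(x)=\frac{\sum_j\max\{0,x_j-\delta\}\,r_j}{\sum_j\max\{0,x_j-\delta\}}. \]
The denominator is positive, since some $x_j$ is at least $1/p$.
The map $q$ is linearly homotopic to the identity of $Q$.

For a given $x$, the balls $B_j$ with $x_j>0$ are pairwise disjoint.
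So if $x_j>\delta$, then $\eta_{t(x)}(D_j)=\eta^j_1(D_j)$, and $r_j$ is disjoint from $f_{t(x)}^{-1}(J)$.
It follows that $q(x)$ and $\Phi(t(x))$ lie in a common simplex of $\cD$.
Hence the inclusion of $Q$ is homotopic to $\Phi\circ t$, which factors through the contractible cube.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bac10}
D. Bachman, \textit{Topological index theory for surfaces in 3-manifolds}, Geom. Topol. \textbf{14} (2010), 585--609.

\bibitem{Cho08}
S. Cho, \textit{Homeomorphisms of the 3-sphere that preserve a Heegaard splitting of genus two}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1113--1123.

\bibitem{CKL}
S. Cho, Y. Koda and J. H. Lee, \textit{The Powell Conjecture for the genus-three Heegaard splitting of the 3-sphere}, arXiv:2402.07438.

\bibitem{FM12}
B. Farb and D. Margalit, \textit{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FLP}
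A. Fathi, F. Laudenbach and V. Po\'enaru, \textit{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem{FS18}
M. Freedman and M. Scharlemann, \textit{Powell moves and the Goeritz group}, arXiv:1804.05909.

\bibitem{Goe33}
L. Goeritz, \textit{Die Abbildungen der Brezelfl\"ache und der Vollbrezel vom Geschlecht 2}, Abh. Math. Sem. Univ. Hamburg \textbf{9} (1933), 244--259.

\bibitem{Hem01}
J. Hempel, \textit{3-manifolds as viewed from the curve complex}, Topology \textbf{40} (2001), 631--657.

\bibitem{HIKK}
S. Hirose, D. Iguchi, E. Kin and Y. Koda, \textit{Goeritz groups of bridge decompositions}, Int. Math. Res. Not. IMRN (2022); arXiv:2004.03098.

\bibitem{Igu26}
D. Iguchi, \textit{A proof of Powell's conjecture on the Goeritz group of $S^3$}, arXiv:2605.21905.

\bibitem{IK21}
D. Iguchi and Y. Koda, \textit{Distance and the Goeritz groups of bridge decompositions}, arXiv:2105.00631.

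\bibitem{Iva02}
N. V. Ivanov, \textit{Mapping class groups}, Handbook of geometric topology, North-Holland, 2002, 523--633.

\bibitem{KLS09}
A. E. Kent, C. J. Leininger and S. Schleimer, \textit{Trees and mapping class groups}, J. Reine Angew. Math. \textbf{637} (2009), 1--21.

\bibitem{MM99}
H. A. Masur and Y. N. Minsky, \textit{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem{McC91}
D. McCullough, \textit{Virtually geometrically finite mapping class groups of 3-manifolds}, J. Differential Geom. \textbf{33} (1991), 1--65.

\bibitem{MY82}
W. H. Meeks III and S.-T. Yau, \textit{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology \textbf{21} (1982), 409--442.

\bibitem{Neu54}
B. H. Neumann, \textit{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem{Ota82}
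J.-P. Otal, \textit{Pr\'esentations en ponts du n\oe ud trivial}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{294} (1982), 553--556.

\bibitem{Zup20}
A. Zupan, \textit{The Powell conjecture and reducing sphere complexes}, J. Lond. Math. Soc. (2) \textbf{101} (2020), 328--348.

\end{thebibliography}

\end{document}
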